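# The algebraic modular functor conjecture in quantum Teichmüller theory beyond type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an adjoint simple group $G$ and a marked surface $S$, cluster quantization of the moduli space of $G$-local systems gives an algebra $\mathbb L_{G,S}$ with an action of the mapping class group. The algebraic modular functor conjecture of Fock and Goncharov describes how this algebra changes when $S$ is cut along a simple closed curve. Schrader and Shapiro proved it for $PGL_{n+1}$. We prove it in all remaining Dynkin types. We also extend their stronger theorem to these types: the whole of $\mathbb L_{G,S}$ is canonically and equivariantly isomorphic to a ring defined on the cut surface by residue conditions. The isomorphism conjugates the Dehn twist to its monomial part, and its image is found by reduction to rank one.

## 1. Introduction

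Let $G$ be an adjoint simple group with maximal torus $T$ and Weyl group $W$. Let $S$ be an oriented surface with punctures and boundary marked points, jointly called special points. The moduli space of $G$-local systems on $S$, with flags at the special points and pinnings along the boundary, is a cluster Poisson variety. This was discovered by Fock and Goncharov in type $A$ [FG06b] and proved for every $G$ by Goncharov and Shen [GS19]. Its quantization [FG09a, FG09b] is the universal Laurent ring $\mathbb L_{G,S}$. Each puncture contributes a central copy of $\mathcal O(T)$. It also contributes an action of $W$, unless it is the only special point of its component.

Call a simple closed curve $c$ *isolatable* if it bounds neither a disk nor a once-punctured disk, and every component of $S\smallsetminus c$ contains a special point. Let $S^\circ$ be obtained by cutting along $c$ and shrinking the two new circles to punctures $p_\pm$. Let $\mathcal I_c\subset\mathbb L_{G,S^\circ}$ be the ideal identifying each character of $T$ at $p_+$ with the dual character at $p_-$. The diagonal copy of $W$ preserves $\mathcal I_c$. Write $\Gamma_{S;c}$ for the centralizer of the Dehn twist along $c$ in the mapping class group.

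**Conjecture 1.1** ([FG09a, §6.2], [GS19]; formulation of [SS25]). *For every isolatable $c$ there are a canonical subalgebra $R_G(c)\subset \mathbb L_{G,S}$ and a $\Gamma_{S;c}$-equivariant isomorphism from its centralizer,*
$$\mathbb L_{G,S}^{R_G(c)}\simeq(\mathbb L_{G,S^\circ}/\mathcal I_c)^W,$$
*which takes $R_G(c)$ onto $\mathcal O(T)^W$.*

Schrader and Shapiro [SS25] proved this for $G=PGL_{n+1}$. By adjoining twist coordinates to the cut surface and imposing residue conditions of Ginzburg–Kapranov–Vasserot type [GKV97], they reconstructed all of $\mathbb L_{G,S}$. Their proof uses a chart containing the Toda quiver, together with $q$-Whittaker polynomials and Baxter operators for $GL_{n+1}$. To our knowledge no case outside type $A$ was known.

**Main Theorem.** *Let $G$ be an adjoint simple group other than $PGL_2$ and $PGL_3$, and let $c\subset S$ be isolatable. There is a canonical $\Gamma_{S;c}$-equivariant isomorphism of $\mathbb Z[q^{\pm1/2}]$-algebras*
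$$\eta_c\colon\mathbb L_{G,S}\simeq\mathbb L_{\rm res}$$
*onto the residue universal Laurent ring of the cut surface (Definition 4.1). It restricts to an isomorphism as in Conjecture 1.1. Moreover, the centralizer of $R_G(c)$ equals the fixed ring of the Dehn twist along $c$.*

The two excluded groups are treated in [SS25] (see also Remark 7.3), so Conjecture 1.1 holds in every Dynkin type. We do not treat non-isolatable curves, which lie outside the conjecture and are partly covered in type $A$ by [SS25]. Nor do we treat the Hilbert space version of the conjecture.

The proof runs as follows. In a chart adapted to $c$, the Dehn twist is conjugation by a product $\Theta$ of quantum dilogarithms followed by a monomial map $\gamma^{-1}$. The equation $\Omega=\gamma(\Omega)\Theta$ has a unique series solution, and up to normalization $\eta_c$ is conjugation by $\Omega$. For each simple root, $\eta_c$ factors into the transform for the Kronecker quiver and a map preserving the symmetry and residue conditions for that root. An argument with the Weyl group then controls all other poles, both for $\eta_c$ and for its inverse (Theorem 5.5). Independence of the chart follows from the uniqueness of $\Omega$ (Theorem 6.2). Finally, a theta basis identifies the degree zero part with the quotient by $\mathcal I_c$ (Proposition 7.2).

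The twist coordinates and the residue ring are modelled on [SS25]. For the Toda quiver, $\Omega$ is essentially the fermionic formula of [FFJMM09]. Characterizing Toda eigenfunctions by a time translation operator is a method of Di Francesco and Kedem [DK24]. Our removal of poles resembles the classical treatment of Harish-Chandra series. Residue descriptions of Coulomb branches for general groups are due to Klyuev [Kl26].

## 2. Quantum cluster varieties

In this section we fix conventions and list the facts we use about the cluster structures of [GS19].

### 2.1. Seeds and universal Laurent rings

Put $\Bbbk=\mathbb Z[q^{\pm1/2}]$. A lattice $\Lambda$ with a $\frac12\mathbb Z$-valued skew form $\omega$ defines a quantum torus $\mathcal T$, with $\Bbbk$-basis $Y_v$ and product $Y_vY_{v'}=q^{\omega(v,v')}Y_{v+v'}$. A *seed* is a finite family of nonzero *mutable vectors* $e\in\Lambda$, with multipliers $d_e\in\mathbb Z_{>0}$ such that $\omega(e,\Lambda)\subset d_e\mathbb Z$. We do not require these vectors to be linearly independent.

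Let $\Psi_q(x)=\prod_{m\ge0}(1+q^{2m+1}x)^{-1}\in\mathbb Q(q)[[x]]$ and $\Psi_e=\Psi_{q^{d_e}}(Y_e)$. With $n=\omega(e,v)/d_e$ we have
$$\operatorname{Ad}\Psi_e(Y_v)=\begin{cases}Y_v\prod_{j=1}^{n}(1+q^{(2j-1)d_e}Y_e),&n\ge0,\\ Y_v\prod_{j=1}^{-n}(1+q^{(1-2j)d_e}Y_e)^{-1},&n<0.\end{cases}\tag{2.1}$$

The mutation $\mu_e^\pm$ replaces $e$ by $-e$ and every other $e'$ by $e'+[\pm\omega(e,e')/d_e]_+e$. Its transition map is $\operatorname{Ad}\Psi_{\pm e}^{\pm1}$. The two signs differ by an isometry of $\Lambda$. The *universal Laurent ring* $\mathbb L$ consists of the elements that stay in $\mathcal T$ under all sequences of mutations.

Set $\mathbb L_e=\{f\in\mathcal T:\operatorname{Ad}\Psi_e(f)\in\mathcal T\}$. This ring is graded by $\Lambda/\mathbb Ze$, and it contains $Y_v$ whenever $\omega(e,v)\ge0$. We need the following form of [BZ05, Theorem 5.1].

**Lemma 2.1.** *If no two mutable vectors lie on one ray, then $\mathbb L=\bigcap_e\mathbb L_e$.*

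*Proof.* For any seed and any ray $\rho$, define $\mathbb L_\rho$ like $\mathbb L_e$, using the product of the $\Psi_{e'}$ with $e'\in\rho$. It suffices to show that mutation at $e$ maps $\bigcap_\rho\mathbb L_\rho$ into the corresponding ring of the new seed.

Suppose $\rho\not\subset\mathbb Re$, and choose the sign so that $\omega(\rho,\pm e)\ge0$. Then $\mu_e^\pm$ does not change the family of vectors on $\rho$, and $Y_{\pm e}\in\mathbb L_\rho$. Grade by $\Lambda$ modulo the line of $\rho$. Each component of $\operatorname{Ad}\Psi_{\pm e}^{\pm1}(f)$ is a finite combination of components of the elements $Y_{\pm e}^afY_{\pm e}^b$, so it lies in $\mathbb L_\rho$.

For the two rays in $\mathbb Re$, the conditions are divisibility conditions given by (2.1), with one factor for each mutable vector on the ray. Mutation removes the factor belonging to $e$ and inserts the one belonging to $-e$. ∎

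### 2.2. Charts from triangulations

Let $Q$ be the root lattice and $Q^+$ its positive cone. Normalize the invariant form so that the $d_i=(\alpha_i,\alpha_i)/2$ are coprime positive integers. Put $q_\alpha=q^{(\alpha,\alpha)/2}$ and $q_i=q_{\alpha_i}$. A *chart* is an ideal triangulation with a choice of apex and of reduced word for $w_0$ in each triangle. We use the following results of [GS19]; see also [FG06a, GS18, IIO21].

**(a)** Every chart has a lattice and a quantum torus, obtained by amalgamation. Transition maps between charts are composed of mutations inside single triangles and quadrilaterals. They depend only on the two charts and are equivariant under mapping classes. If there is no self-folded triangle, the amalgamated seed belongs to the cluster atlas defining $\mathbb L_{G,S}$.

**(b)** Consider a *fan* of consecutive triangles with a common apex, and let $(i_1,\dots,i_n)$ be the concatenation of their words. Its lattice has a basis consisting of vectors $t_1,\dots,t_n$, vectors $K_i$ indexed by the simple roots, and the vertices $b$ on the bases of the triangles. We have
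$$\omega(t_k,t_l)=\tfrac12(\alpha_{i_k},\alpha_{i_l})\quad(k<l),\qquad \omega(t_k,K_j)=\tfrac12(\alpha_{i_k},\alpha_j),\qquad\omega(K_i,K_j)=\omega(b,K_j)=0.$$
Also $\omega(b,t_k)\ge0$, and this number is nonzero for only one $k$.

Let $t'$ and $t''$ be the first and last of the $t_k$ with $i_k=i$. The quiver vertices of *level $i$* are $t'$, the successive differences of these $t_k$, and $K_i-t''$. They have multiplier $d_i$, and the first and last lie on the outer sides of the fan. If those sides are boundary intervals, the monomials $Y_{K_i}$ and the potentials $E_i=\sum_{i_k=i}Y_{t_k}$ do not depend on the chart.

**(c)** Suppose two triangles have apexes at opposite ends of their common edge. The flip of that edge is realized by shuffling one word through the other, with one mutation whenever two letters of the same level cross.

**(d)** Suppose a fan closes up around a puncture. Then the $K_i$ become the central vectors of the puncture, and the vertices of level $i$ form a cycle. The reflection $s_i$ acts as follows: mutate at all vertices of the cycle but one, exchange the last mutated vertex with the remaining one, and mutate back.

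## 3. Special cluster charts for collars

In this section we place the seeds of $S$ and $S^\circ$ on one lattice and compute the Dehn twist.

### 3.1. Three seeds

**Definition 3.1.** A chart on $S$ is a *collar chart* if:

- each edge meets $c$ at most once;
- the apex of each triangle crossed by $c$ is the corner that $c$ cuts off;
- the crossed triangles form two fans $F_\pm$, whose bases lie on the two sides of $c$.

The two fans share their first sides and their last sides. Cutting along these two edges gives a surface $S^\flat$. If we then glue the two outer sides of each fan to each other, we get a chart on $S^\circ$. The apexes become $p_\pm$, and the glued sides become arcs $a_\pm$, which we call *slits*. Conversely, take a chart on $S^\circ$ with apexes at $p_\pm$ and no edge having both ends in $\{p_+,p_-\}$. Together with a choice of slits, it determines a collar chart up to Dehn twists along $c$.

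Write $(i_1,\dots,i_n)$, $t_k$, $K_i^+$ for the data of $F_+$. Write $(j_1,\dots,j_{n'})$, $u_l$, $K_i^-$ for those of $F_-$, with its levels relabelled by $-w_0$. All vertices $b$ outside the levels of the two fans are called *external*. They satisfy
$$\omega(b,K_i^\pm)=0,\qquad\omega(b,t_k)\ge0,\qquad\omega(b,u_l)\ge0.\tag{3.1}$$
The lattice $\Lambda$ of $S$ is spanned by the external vertices, the $t_k+u_l$ with $i_k=j_l$, and the $\delta_i=K_i^++K_i^-$.

Let $\Lambda^\diamond$ be the lattice of $S^\flat$ with the pairings $\omega(t_k,K_j^+)$ and $\omega(u_l,K_j^-)$ doubled. It contains the lattice of $S^\circ$, which is spanned by the external vertices, the differences within levels, and the $K_i^\pm$. The additional directions are twist coordinates, as for the tacked circles of [SS25]. Take the orthogonal complement of the vectors $K_i^+-K_i^-$ in $\Lambda^\diamond$ and divide by these vectors. The result is isometric to $\Lambda$, with $K_i^\pm\mapsto\delta_i$, and we identify the two.

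In $\Lambda^\diamond$ we extend the indices to $\mathbb Z$ by $t_{k+n}=t_k+K^+_{i_k}$ and $u_{l+n'}=u_l+K_{j_l}^-$. Then
$$\omega(t_k,t_m)=\tfrac12(\alpha_{i_k},\alpha_{i_m})\Big(\Big\lfloor\tfrac{m-k}n\Big\rfloor+\Big\lceil\tfrac{m-k}n\Big\rceil\Big),\tag{3.2}$$
and similarly for the $u_l$.

The lattice $\Lambda$ carries three seeds.

- The *$\flat$-seed* consists of the mutable external vertices and the successive differences within each level of each fan. Its universal Laurent ring is $\mathbb L^\flat$.
- The *glued seed* has, in addition, $t'+u'$ and $\delta_i-t''-u''$ at each level $i$. It is the amalgamated seed of $S$. Its ring is $\mathbb L$.
- The *cut seed* has instead $\delta_i+t'-t''$ and $\delta_i+u'-u''$. It is the image of the amalgamated seed of $S^\circ$. Its ring is $\mathbb L^c$.

Extend $\alpha_i\mapsto\delta_i$ linearly to $\beta\mapsto\delta_\beta$, and put $w^\beta=Y_{\delta_\beta}$. Define the *degree* $\nu\colon\Lambda\to Q$ by $\omega(v,\delta_\beta)=(\nu(v),\beta)$. Then $t_k+u_l$ has degree $\alpha_{i_k}$, and all vectors of the cut seed have degree zero. The degree zero sublattice $\Lambda_0$ is the lattice of $S^\circ$ modulo the $K_i^+-K_i^-$.

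### 3.2. The Weyl group

A reduced word for $w_0$ is *standard* if it alternates the two halves of a bipartite Coxeter element. From now on we assume $G\ne PGL_2,PGL_3$ whenever standard words are mentioned. Each letter then occurs at least twice.

Fix $i$. Apply $\mu^+$ successively at $t_k-t'$, as $k$ runs in increasing order through the occurrences of $i$ after the first. Do the same in $F_-$. We call this *merging* level $i$ and write $m_i$ for its transition map. Put
$$\sigma_i=t'+u',\qquad x_i=\sum_{i_k=j_l=i}Y_{t_k+u_l},\qquad b^+=t'-t'',\qquad b^-=u'-u'',$$
where the sum is over $1\le k\le n$ and $1\le l\le n'$.

**Lemma 3.2.** *We have $m_i(x_i)=Y_{\sigma_i}$, and the merged glued seed contains $\sigma_i$ and $\delta_i-\sigma_i$. For standard words, the merged seed of $S^\circ$ contains $b^\pm$ and $b^\pm+K_i^\pm$. Only $b^+$ and $b^++K_i^+$ among its vertices pair nontrivially with $t'$, and similarly for $u'$.*

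*Proof.* Each step is at a vector $e=t_k-t'$ with $\omega(e,t')=\omega(e,t_k)=-d_i$. This vector is orthogonal to the later $t$'s of level $i$. By (2.1), the step replaces $Y_{t'}+Y_{t_k}$ by $Y_{t'}$. The mutation rule produces $-e$ and the level-$i$ vectors of the word with the $k$-th letter deleted. The only exception is the last step, which leaves $K_i^++t'-t''$ in place.

Every other vertex $v$ pairs nonnegatively with the $t$'s of level $i$. The step replaces $\omega(v,t')$ by $\min(\omega(v,t'),\omega(v,t_k))$. Thus $\omega(v,t')$ ends as the minimum of these pairings, and for standard words this minimum is zero. Indeed:

- a vertex of another level pairs only with letters $i$ lying between two consecutive occurrences of its own letter;
- an external vertex pairs with at most one letter per triangle;
- a discarded vector $-e$ is orthogonal to all later letters $i$. ∎

Define an isometry of $\Lambda$, and an automorphism of $\operatorname{Frac}\mathcal T$, by
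$$r_i(v)=v-d_i^{-1}\big(\omega(v,\delta_i)\sigma_i+\omega(\sigma_i,v)\delta_i\big),\qquad s_i=m_i^{-1}r_im_i.$$
Thus $r_i$ is $-1$ on the span of $\sigma_i,\delta_i$ and $+1$ on its orthogonal complement. The map $s_i$ reflects degrees and sends $w^\beta$ to $w^{s_i\beta}$. For standard words, Lemma 3.2 and (d) show that in degree zero $s_i$ is the diagonal action of the simple reflection at $p_\pm$.

Call a collar chart *good* if its fans carry standard words and its amalgamated seeds on $S$ and $S^\circ$ belong to the respective atlases. The once-punctured monogon has only one triangulation, and its atlas is by definition generated by the amalgamated seed.

**Lemma 3.3.** *Good collar charts exist.*

*Proof.* Fill in $p_\pm$, triangulate, double one or two edges, and put $p_\pm$ in the resulting bigons as bivalent vertices. Once-punctured monogons aside, this gives a chart without self-folded triangles unless $S^\circ$ is a twice-punctured monogon or a thrice-punctured sphere. So (a) applies, except in these two cases.

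In these cases take one triangle in each fan. The triangulation of $S$ then has no self-folded triangle. The surface $S^\circ$ also has a triangulation without self-folded triangles that contains $a_\pm$ and an edge $p_+p_-$, and has no loop at $p_\pm$. Give it apexes at $p_+$ and standard words. Mutate its seed, inside $S^\flat$, to our chart. We get a seed of the atlas that can differ from the amalgamated one only on the slits.

Merge level $i$ at $p_+$ in both charts. In each, $E_i$ becomes a monomial that pairs with exactly one mutable vector $b^+$ of $S^\flat$. So in both charts $b^+$ carries the same cluster $\mathcal A$-variable, namely $E_i$ up to frozen factors. Seeds sharing a cluster variable are connected by mutations avoiding it [CL20]. Such mutations preserve the property that the level-$i$ vector on $a_+$ equals $b^++K_i^+$. This property holds in the first chart by Lemma 3.2, hence in ours. Undoing the merging shows that the vector is the amalgamated one. The same argument applies to $a_-$. ∎

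### 3.3. Dehn twists

Let $\gamma(v)=v+\delta_{\nu(v)}$, an isometry of $\Lambda$. List the vectors $t_k+u_l$ with $i_k=j_l$, $1\le k\le n$, $1\le l\le n'$ as $e_1,\dots,e_M$, in any order refining the product order on $(k,l)$. Put $\Theta=\Psi_{e_M}\cdots\Psi_{e_1}$.

**Proposition 3.4.** *The mutations $\mu^+_{e_1},\dots,\mu^+_{e_M}$ can be applied in turn to the glued seed. At each step, every mutable vector $e'$ outside the level of $e_a$ satisfies $\omega(e',e_a)\ge0$ and is unchanged. The Dehn twist, in one of its two directions, acts by*
$$\tau=\gamma^{-1}\circ\operatorname{Ad}\Theta.$$

*Proof.* Extend the block $(-u_{n'},\dots,-u_1,t_1,\dots,t_n)$ periodically, each entry increasing by the $\delta$ of its level from one block to the next. The level vectors of the glued seed are the differences $z'-z$ of consecutive entries of equal level. Any shuffle of the $t$'s and $u$'s in the block defines a seed in the same way.

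Suppose $(-u_l,t_k)$ are adjacent entries of level $i$, and put $e=t_k+u_l$. By (3.2), an entry $z$ of level $j$ has $\omega(e,z)=\frac12(\alpha_i,\alpha_j)\epsilon(z)$. Here $\epsilon=2a$ on the $a$-th translate of the pair, and $\epsilon=2a+1$ between that translate and the next.

Hence $\omega(e,z'-z)\le0$ for $j\neq i$. Also $\omega(e,b)\le0$ for external $b$, by (3.1). At level $i$, only the two neighbours of $e$ pair with it, each with value $d_i$; if they coincide, the value is $2d_i$. So $\mu_e^+$ produces exactly the seed in which $-u_l$ and $t_k$ are interchanged.

Simultaneously available mutations are orthogonal, so $\Theta$ does not depend on the order. After all steps the seed is the image of the initial one under $\gamma$. By (c), the steps realize the flips that carry $F_+$ once across $F_-$, and these flips produce the Dehn-twisted chart. ∎

An *$i$-string* of a graded series is the sum of its components with degrees in one coset of $\mathbb Z\alpha_i$. Let $\mathbb L_i$ be the universal Laurent ring of the level-$i$ part of the glued seed.

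**Corollary 3.5.** *Over $\mathbb Q(q^{1/2})$ we have $\Theta=\Psi_{q_i}(x_i)\,\Theta^{(i)}$. Here all $i$-strings of $\Theta^{(i)}$ lie in $\mathbb L_i$, and the one through degree zero is $1$. All components of $\Theta$ lie in $\mathbb L^\flat$.*

*Proof.* Move the factors of level $i$ to the left. Their product is $\Psi_{q_i}(x_i)$, because $\Psi_q(x+y)=\Psi_q(y)\Psi_q(x)$ when $xy=q^2yx$.

Every other factor becomes a dilogarithm of $\operatorname{Ad}P^{-1}(Y_{e_a})$, where $P$ is the product of the preceding factors of level $i$. Now $\operatorname{Ad}P$ is the transition map to the current level-$i$ seed. In that seed $Y_{e_a}$ is universally Laurent, by Proposition 3.4 and Lemma 2.1. This proves the first claim.

If $e$ is a $\flat$-vector of level $i$, then $x_i\in\mathbb L_e$ by (2.1), and $\mathbb L_i\subset\mathbb L_e$. If $e$ is external, every $Y_{e_a}$ lies in $\mathbb L_e$ by (3.1). ∎

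## 4. The residue universal Laurent ring

In this section we define the target of the cutting isomorphism. It uses only $S^\circ$ and its slits.

Let $\mathbb K$ be an algebraic closure of $\mathbb Q(q^{1/2})$. Put $\mathcal O=\mathbb K[w^\beta]_{\beta\in Q}$ and $\mathcal R=\operatorname{Frac}\mathcal O$. Let $\mathcal F=\bigoplus_\nu\mathcal F_\nu$ be obtained from $\mathcal T\otimes\mathbb K$ by inverting all nonzero elements of degree zero.

For an irreducible $\pi\in\mathcal O$, left divisibility by $\pi$ defines an order of vanishing on each $\mathcal F_\nu$. This is a valuation in degree zero, since the degree zero torus modulo $\pi$ is a domain. The $\flat$-mutations preserve it, because the $\flat$-vectors are independent of the $\delta_i$ and so the binomials in (2.1) have order zero. Consequently $s_i$ carries poles along $\pi$ to poles along $s_i\pi$. An element of $\mathcal R\mathbb L^\flat$ without poles lies in $\mathbb L^\flat\otimes\mathbb K$.

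A pole along a polynomial in a single $w^\beta$ is said to have *direction* $\mathbb Q\beta$. Put $\pi_{\alpha,k}=1-q_\alpha^{2k}w^\alpha$ for a root $\alpha$ and $k\in\mathbb Z$.

**Definition 4.1.** In a good collar chart, $\mathbb L_{\rm res}$ consists of the elements $B=\sum B_\nu\in\mathcal F$ such that:

1. $\pi B\in\mathbb L^c$ for some product $\pi$ of elements $\pi_{\alpha,k}$;
2. $s_iB_\nu=B_{s_i\nu}$ for all $i$ and $\nu$;
3. for all $i,k,\nu$, the component $B_\nu$ has at most a simple pole along $\pi_{\alpha_i,k}$, and
$$B_\nu+B_{\nu-m\alpha_i}\,x_i^{\,m},\qquad m=\langle\nu,\alpha_i^\vee\rangle-k,$$
has no pole there.

For an arbitrary collar chart, define $\mathbb L^\flat_{\rm res}$ in the same way, with $\mathbb L^\flat$ in place of $\mathbb L^c$.

**Lemma 4.2.** *In a good chart, $\mathbb L^\flat_{\rm res}=\mathbb L_{\rm res}$.*

*Proof.* Let $B\in\mathbb L_{\rm res}^\flat$, and choose $\pi$ in (1) to be $W$-invariant. Then $m_i(\pi B)$ is $r_i$-invariant and lies in $\mathbb L_{b^\pm}$. Since $r_i(b^\pm)=b^\pm+\delta_i$, it also lies in $\mathbb L_{b^\pm+\delta_i}$.

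Apply Lemma 2.1 in the merged chart to the $\flat$-seed enlarged by these two vectors. It shows that $\pi B$ stays Laurent under mutation at the two extra cut vectors of level $i$. This holds for every $i$, so Lemma 2.1 gives $\pi B\in\mathbb L^c$. The opposite inclusion is clear. ∎

## 5. Algebraic Whittaker transform

In this section we construct the isomorphism in a fixed collar chart. All rings are extended to $\mathbb K$ until the last step of the proof of Theorem 5.5.

### 5.1. The transform

Let $\widehat{\mathcal F}$ be the ring of series whose degrees lie in finitely many translates of $Q^+$. The map $\gamma$ acts on $\mathcal F_\nu$ as left multiplication by $g_\nu=q^{(\nu,\nu)}w^\nu$. Hence there is a unique $\Omega=1+\sum_{\nu>0}\Omega_\nu$ with $\Omega=\gamma(\Omega)\Theta$. It is given by
$$\Omega_\nu=(1-g_\nu)^{-1}\sum_{\mu<\nu}g_\mu\Omega_\mu\Theta_{\nu-\mu}.\tag{5.1}$$
By Corollary 3.5, the components of $\Omega^{\pm1}$ lie in $\mathcal R\mathbb L^\flat$. All their poles have directions meeting $Q^+\smallsetminus0$.

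Let $\chi$ be the character of $Q$ with $\chi(\alpha_i)=-q_i^{-1}$. Let $N$ be the automorphism that multiplies $\mathcal F_\nu$ on the left by
$$\chi(\nu)\prod_{\alpha>0}(q_\alpha^2w^\alpha;q_\alpha^2)_{\langle\nu,\alpha^\vee\rangle},\qquad (a;p)_m=(a;p)_\infty/(ap^m;p)_\infty.$$
Apart from $\chi$, this is conjugation by $\prod_{\alpha>0}(q_\alpha^2w^\alpha;q_\alpha^2)_\infty$. We define
$$\eta=N\circ\operatorname{Ad}\Omega,\qquad\text{so that}\qquad\eta\circ\tau=\gamma^{-1}\circ\eta.\tag{5.2}$$

### 5.2. Rank one

Write $N=N^{(i)}N_i$, where $N_i$ contains $\chi$ and the factor $\alpha=\alpha_i$. Let $\Omega_i$ solve $\Omega_i=\gamma(\Omega_i)\Psi_{q_i}(x_i)$, and put $\eta_i=N_i\circ\operatorname{Ad}\Omega_i$. The maps $\eta_i^{\pm1}$ preserve $i$-strings and create poles only in direction $\alpha_i$.

Set $\mathbb M_i=m_i^{-1}(\mathbb L_{\sigma_i}\cap\mathbb L_{\delta_i-\sigma_i})$. By Lemmas 2.1 and 3.2,
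$$\mathbb L_i\subset\mathbb M_i,\qquad\mathbb L=\mathbb L^\flat\cap\bigcap_i\mathbb M_i.\tag{5.3}$$

Let $\mathcal B_i\subset\widehat{\mathcal F}$ consist of the series with components in $\mathcal R\,m_i^{-1}(\mathcal T)$ that satisfy (2) and (3) of Definition 4.1 for this $i$, and whose poles in direction $\alpha_i$ lie only along the $\pi_{\alpha_i,k}$. By (2), their $i$-strings are finite. Let $\mathcal B_i^0\subset\mathcal B_i$ consist of the finite sums with no other poles.

**Proposition 5.1.** *The map $\eta_i$ takes $\mathbb M_i$ bijectively onto $\mathcal B_i^0$.*

*Proof.* Conjugate by $m_i$, drop the index $i$, and write $q$ for $q_i$. Let $\Pi=\mathbb Z\sigma+\mathbb Z\delta$. Each $v\in\Lambda$ is the sum of a vector in $\frac12\Pi$ and a vector orthogonal to $\Pi$. Both sides of the claim split over the cosets of $\Pi$. It therefore suffices to treat the lattice $\frac12\Pi$.

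Put $D=Y_{\sigma/2}$ and $z=Y_{\delta/2}$. Then $Dz=qzD$, $x=D^2$ and $w=z^2$, and $r$ inverts $D$ and $z$.

Let $\tau=\gamma^{-1}\operatorname{Ad}\Psi_\sigma$ and $A_k=\tau^k(D^{-1})$. By (2.1),
$$A_1=Y_{(\delta-\sigma)/2},\qquad A_2=Y_{\delta-\sigma/2}+Y_{\sigma/2},\qquad A_{-1}=Y_{-(\sigma+\delta)/2}+Y_{(\sigma-\delta)/2}.$$
The ring $\mathbb M$ is the quantum upper cluster algebra of the Kronecker quiver. It is generated by $A_{-1},A_0,A_1,A_2$, since this seed is acyclic [BZ05, §7]. It contains all $A_k$, and it contains the $\tau$-invariant element $H=z+z^{-1}+Y_{\sigma-\delta/2}$. One checks that $HA_0=q^{1/2}A_1+q^{-1/2}A_{-1}$.

By (5.2), $\eta(H)$ is $\gamma$-invariant. It thus has degree zero, and so equals $z+z^{-1}$. Now $\gamma$ multiplies the $D^a$-component of any series by $q^{a^2/2}z^a$. The relation for $HA_0$ therefore forces $a=\pm1$ in $\eta(A_0)$. The first term of $\Omega$ is $(q-q^{-1})^{-1}(1-q^2w)^{-1}D^2$, so
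$$\operatorname{Ad}\Omega(A_0)=D^{-1}+\frac{qw}{(1-w)(1-q^2w)}\,D.$$
Applying $N$ and $\gamma^{-k}$ gives, up to a nonzero scalar,
$$\eta(A_k)=\frac{z^k}{1-z^2}D^{-1}+\frac{z^{-k}}{1-z^{-2}}D.\tag{5.4}$$

Let $D$ act on functions by $f(z)\mapsto f(qz)$. By (5.4), every $B=\sum b_a(z)D^a\in\eta(\mathbb M)$ is $r$-invariant and preserves $\mathbb K[z+z^{-1}]$. We may assume that $a$ has fixed parity.

Fix a point $z_0\neq0$. Distinct points $q^az_0$ and $q^{a'}z_0$ have the same value of $z+z^{-1}$ only when $z_0^2=q^{-2k}$ and $a+a'=2k$. Jets of a polynomial at distinct points can be prescribed independently. So each unpaired $b_a$ is regular at $z_0$. For each pair, $b_af(q^az)+b_{a'}f(q^{a'}z)$ is regular for all symmetric $f$. Taking $f=1$ and $f=z+z^{-1}$ shows that $b_a+b_{a'}$ and $(z^2-q^{-2k})b_a$ are regular. Thus $\eta(\mathbb M)\subset\mathcal B^0$.

Conversely, let $B\in\mathcal B^0$ have lowest term $b_{-a}D^{-a}$. By symmetry its exponents lie in $[-a,a]$. Condition (3) then allows poles of $b_{-a}$ only at $z^2=q^{2j}$ with $0\le j<a$. If $a>0$, the lowest terms of the elements $\eta(A_kA_0^{a-1})$ are nonzero multiples of
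$$z^k\prod_{j=0}^{a-1}(1-q^{-2j}z^2)^{-1}D^{-a},\qquad k\in\mathbb Z.$$
Subtracting a combination of these elements lowers $a$. If $a=0$, then $B$ is a polynomial in $\eta(H)$. ∎

### 5.3. Reduction to rank one

**Lemma 5.2.** *The set $\mathcal B_i$ is a ring, and it is stable under $\gamma^{\pm1}$ and $(N^{(i)})^{\pm1}$. Its $i$-strings not passing through degree zero are stable under $(1-\gamma)^{-1}$.*

*Proof.* Suppose the $c_\nu\in\mathcal R$ have no poles in direction $\alpha_i$, and satisfy
$$s_ic_\nu=c_{s_i\nu},\qquad c_\nu=c_{s_i\nu+k\alpha_i}\ \text{ on }\ \pi_{\alpha_i,k}=0.$$
Then $B\mapsto\sum c_\nu B_\nu$ preserves the conditions defining $\mathcal B_i$, string by string. We check these hypotheses in each case.

With $m=\langle\nu,\alpha_i^\vee\rangle-k$ we have $g_{\nu-m\alpha_i}=g_\nu\,(q_i^{2k}w^{\alpha_i})^{-m}$. This covers $\gamma^{\pm1}$ and $(1-\gamma)^{-1}$.

Let $q^{2\nu}w$ denote the point of $T$ with coordinates $q^{2(\nu,\beta)}w^\beta$. On $\pi_{\alpha_i,k}=0$ we have $s_i(q^{2\nu}w)=q^{2(s_i\nu+k\alpha_i)}w$. Let $\mathcal S$ be the set of nonzero $s_i$-invariant elements of $\mathcal O$ with no factor in direction $\alpha_i$. For $\pi\in\mathcal S$, the multipliers $\pi(w)^{\pm1}$ and $\pi(q^{2\nu}w)^{\pm1}$ then qualify.

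The same identity covers $N^{(i)}$. Its multiplier is $\Delta(w)/\Delta(q^{2\nu}w)$, where $\Delta$ is the product of $(q_\alpha^2w^\alpha;q_\alpha^2)_\infty$ over the positive roots $\alpha\ne\alpha_i$. Graded by $Q/\mathbb Z\alpha_i$, each term of $\Delta$ is an $s_i$-invariant Laurent polynomial.

It follows that the strings of $\mathcal B_i$ are the strings of $\mathcal S^{-1}\mathcal B_i^0$, and that they are stable under right multiplication by $\mathcal S^{-1}$. Since $\mathcal B_i^0$ is a ring by Proposition 5.1, so is $\mathcal B_i$. ∎

**Proposition 5.3.** *For each $i$ we have $\eta=\zeta_i\circ\eta_i$, where $\zeta_i$ is an automorphism of $\widehat{\mathcal F}$ with $\zeta_i(\mathcal B_i)=\mathcal B_i$.*

*Proof.* Put $V=N_i(\Omega\,\Omega_i^{-1})$, so that $\eta=N^{(i)}\circ\operatorname{Ad}V\circ\eta_i$. Corollary 3.5 and the equations for $\Omega$ and $\Omega_i$ give
$$V=\gamma(V)\,\eta_i(\Theta^{(i)}).$$
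By (5.3) and Proposition 5.1, $\eta_i(\Theta^{(i)})\in\mathcal B_i$. The string of $V$ through degree zero is $1$. Every other string is obtained by applying $(1-\gamma)^{-1}$ to a finite sum of products of lower strings of $\gamma(V)$ with strings of $\eta_i(\Theta^{(i)})$. By induction and Lemma 5.2, $V^{\pm1}\in\mathcal B_i$. Take $\zeta_i=N^{(i)}\circ\operatorname{Ad}V$. ∎

**Lemma 5.4.** *Let $\mathcal D$ be a set of lines, each meeting $Q^+\smallsetminus0$. Suppose that $s_i\ell\in\mathcal D$ whenever $\ell\in\mathcal D$ and $\ell\ne\mathbb Q\alpha_i$. Then every line in $\mathcal D$ is $W$-conjugate to a line of $\mathcal D$ spanned by a simple root.*

*Proof.* Let $\beta\in Q^+$ span a line of $\mathcal D$ that is not simple. Choose $i$ with $(\beta,\alpha_i)>0$. Then $s_i\beta$ spans a line of $\mathcal D$ and has a positive coordinate, so it lies in $Q^+$. Its height is smaller than that of $\beta$, and we conclude by induction. ∎

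### 5.4. The local gluing isomorphism

**Theorem 5.5.** *In every collar chart, $\eta$ is an isomorphism of $\Bbbk$-algebras $\mathbb L\simeq\mathbb L^\flat_{\rm res}$.*

*Proof.* **Step 1: the image.** Let $f\in\mathbb L$ and $B=\eta(f)$. By (5.3) and Propositions 5.1 and 5.3, $B\in\mathcal B_i$ for every $i$. So the set of degrees of $B$ is $W$-invariant. It lies in finitely many translates of $Q^+$, hence is finite.

The components of $B$ lie in $\mathcal R\mathbb L^\flat$. Their poles form a $W$-invariant set, with directions meeting $Q^+\smallsetminus0$. By Lemma 5.4, each pole is conjugate to one in a simple direction. It therefore lies along some $\pi_{\alpha,k}$. Thus $B\in\mathbb L^\flat_{\rm res}$.

**Step 2: preimages have no poles.** Let $B\in\mathbb L^\flat_{\rm res}$ and $f=\eta^{-1}(B)\in\widehat{\mathcal F}$. The components of $f$ lie in $\mathcal R\mathbb L^\flat$. Each of their poles has a direction, which meets $Q^+\smallsetminus0$. Let $\mathcal D$ be the set of these directions.

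By Proposition 5.3, $\eta_i(f)\in\mathcal B_i$. Away from $\mathbb Q\alpha_i$, the series $f$ and $\eta_i(f)$ have poles in the same directions, and $\eta_i(f)$ is $s_i$-invariant. So $\mathcal D$ satisfies the hypothesis of Lemma 5.4.

We claim that $\mathbb Q\alpha_i\notin\mathcal D$. Let $f'$ be an $i$-string of $f$, and choose $\pi\in\mathcal S$ with $\pi\,\eta_i(f')\in\mathcal B_i^0$. By Proposition 5.1, both $P=\eta_i^{-1}(\pi)$ and $Pf'$ lie in $\mathbb M_i$, so they have no poles. The lowest component of $P$ is $\pi$. Solving for $f'$ degree by degree introduces only the denominators $\pi(q^{2\nu}w)$. None of these has a factor in direction $\alpha_i$, which proves the claim.

By Lemma 5.4, $\mathcal D$ is empty. Hence every $f_\nu$ lies in $\mathbb L^\flat$.

**Step 3: preimages are finite.** Grade $\mathcal T$ by giving each $\delta_i$ weight $1$, and the external vertices and all the $e_a$ weight $0$. Let $v_-$ and $v_+$ be the lowest and highest weight of an element. Extend them to $\mathcal R\mathcal T$ by subtracting the values on denominators.

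Induction in (5.1) gives $v_-(\Omega_\nu)\ge0$ and $v_+(\Omega_\nu)\le-\operatorname{ht}\nu$. The same bounds follow for $\Omega^{-1}$. Since $N^{-1}(B)$ is a finite sum, there is a constant $C$ with
$$v_-(f_\nu)\ge-C,\qquad v_+(f_\nu)\le C-\operatorname{ht}\nu.$$
A nonzero Laurent polynomial has $v_-\le v_+$. So $f_\nu=0$ when $\operatorname{ht}\nu>2C$, and $f\in\mathbb L^\flat$.

Now $\eta_i(f)\in\mathcal B_i$ has finitely many strings, and its poles lie only in direction $\alpha_i$. It therefore lies in $\mathcal B_i^0$, so $f\in\mathbb M_i$. By (5.3), $f\in\mathbb L$.

**Step 4: integrality.** Expand all rational functions in nonnegative powers of the $w^{\alpha_i}$. Then $\Omega$ becomes the convergent product $\cdots\gamma^2(\Theta)\gamma(\Theta)\Theta$. By (2.1) and the formula for $N$, the maps $\eta^{\pm1}$ preserve series with coefficients in $\Bbbk$. An element of either ring is defined over $\Bbbk$ exactly when its expansion is. ∎

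**Remark 5.6.** The $s_i$ generate an action of $W$ on all of $\mathcal F$. Indeed, the proof is unaffected by adding frozen directions, so we may assume that the monomials in $\mathbb L$ generate $\Lambda$. A word in the $s_i$ that is trivial in $W$ fixes $\mathcal O$ and every component of $\eta(\mathbb L)$. It thus fixes the lowest term $N(Y_v)$ of $\eta(Y_v)$ for all such monomials, and is the identity.

## 6. Changing the collar

In this section we show that $\eta$ does not depend on the chart. There are two moves between collar charts. Each has a transition map $\mu$ on $S$ and a transition map $\varphi$ between the rings $\mathcal F$ of the cut surface.

**Move A** changes the chart on $S^\flat$. Its transition map consists of mutations away from the outer sides of the fans, and it fixes the $K_i^\pm$. It therefore also acts on the torus of $\Lambda^\diamond$, and this defines $\varphi$. Under our identification of lattices, $\mu=\varphi$.

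**Move B** shifts a slit to the next edge at its puncture. On the cut side, $\varphi$ is the change of origin in the periodic sequence $(t_k)$ or $(u_l)$. This is an isometry by (3.2), and it is the identity on the lattice of $S^\circ$. On $S$, the move carries one triangle across the opposite fan. By Proposition 3.4, $\mu=\varphi\circ\operatorname{Ad}U$, where $U$ is a partial product of $\Theta$.

In both cases $\varphi$ is graded and fixes $\mathcal O$. In degree zero it is the reduction of the usual transition map of $S^\circ$.

**Lemma 6.1.** *Moves A and B connect all collar charts.*

*Proof.* A full turn of Move B is the Dehn twist, and Move A handles charts with the same slits. So it suffices to connect all pairs of slits.

Suppose $a_+,a_+',a_-$ are disjoint. They belong to a triangulation of the required kind: include the arcs bounding thin neighbourhoods of $a_+\cup a_+'$ and of $a_-$, and complete. Move B then replaces $a_+$ by $a_+'$. The same holds with the signs exchanged.

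Any two arcs from a given puncture to special points of $S$ are joined by a chain of successively disjoint arcs. To see this, follow the second arc up to its first crossing with the first, and continue along the first. The new arc is disjoint from the first and has fewer crossings with the second.

Applied in the complement of $a_-$, this shows that the choice of $a_+$ is immaterial. Applied to $a_-$, it finishes the proof, because two disjoint choices of $a_-$ admit a common $a_+$. ∎

**Theorem 6.2.** *For each move, $\eta_2\circ\mu=\varphi\circ\eta_1$. Composites of the maps $\varphi$ depend only on their endpoints, and they identify the rings $\mathbb L_{\rm res}$ of any two good charts. The resulting isomorphism $\eta_c\colon\mathbb L_{G,S}\simeq\mathbb L_{\rm res}$ is $\Gamma_{S;c}$-equivariant.*

*Proof.* First we show that $\operatorname{Ad}\Omega$ is the only map $\operatorname{Ad}\Omega'$, with $\Omega'=1+(\text{positive degrees})$, that intertwines $\tau$ and $\gamma^{-1}$. If $\Omega'$ is another, then $Z=\Omega'\Omega^{-1}$ has $\operatorname{Ad}Z$ commuting with $\gamma$. So $Z^{-1}\gamma(Z)$ commutes with $\mathcal O$. It therefore has degree zero and equals $1$. Hence $Z=\gamma(Z)$, which forces $Z=1$.

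Now write $\mu=\varphi\circ\operatorname{Ad}U$, with $U=1$ for Move A. By (a) we have $\mu\tau_1=\tau_2\mu$. This identity of birational maps holds in $\widehat{\mathcal F}$, as one sees by expanding both sides with respect to a generic height function. The map $\varphi$ commutes with $\gamma$ and $N$. So $\operatorname{Ad}(\varphi^{-1}(\Omega_2)U)$ intertwines $\tau_1$ and $\gamma^{-1}$, and hence equals $\operatorname{Ad}\Omega_1$. This is the first claim.

If $\varphi$ is the composite along a closed chain of moves, then $\varphi\eta=\eta$. Taking the lowest term of $\eta(Y_v)$ shows that $\varphi$ fixes every $Y_v$. The second claim now follows from Lemmas 4.2 and 6.1 and Theorem 5.5.

Finally, an element of $\Gamma_{S;c}$ takes collar charts to collar charts. On each side it acts by relabelling, followed by a transition map. Relabelling commutes with $\eta$. This includes mapping classes that exchange the sides of $c$, since $\Theta$, $\gamma$ and $N$ are symmetric under exchanging the fans and under $-w_0$. Transition maps commute with $\eta$ by the first claim. ∎

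## 7. Gluing for Laurent rings

In this section we identify the degree zero part $\mathbb L^c_0$ with $\mathbb L_{G,S^\circ}/\mathcal I_c$ and finish the proof of the Main Theorem.

### 7.1. Theta bases

The next statement is the theta basis of [GHKK18], quantized in the skew-symmetric case in [DM21]. The finiteness argument is that of [Qin24]; see also [FL26] for related bases. We include a proof because we need unequal multipliers.

**Proposition 7.1.** *Consider a seed with linearly independent mutable vectors, generating a monoid $C$. Suppose its Donaldson–Thomas transformation is a cluster transformation. Then there are a basis $\{\vartheta_m\}_{m\in\Lambda}$ of $\mathbb L$ and a bijection $m\mapsto m^*$ of $\Lambda$ with the following properties.*

1. *The element $\vartheta_m$ is supported in $(m+C)\cap(m^*-C)$, with coefficient $1$ at $m$ and at $m^*$.*
2. *We have $\vartheta_{m+\kappa}=Y_\kappa\vartheta_m$ for $\kappa\in\ker\omega$.*
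3. *At $q=1$ the $\vartheta_m$ form a basis of the classical ring.*

*Proof.* Add frozen directions so that the functionals $\omega(e,\cdot)$ are independent. By hypothesis, each seed $\mathbf s$ of the class has a mutation sequence leading to a seed $\mathbf s[1]$ with $C_{\mathbf s[1]}=-C_{\mathbf s}$. It uses the sign $+$ at vectors of $C_{\mathbf s}$ and the sign $-$ at vectors of $-C_{\mathbf s}$. Its transition map is $\operatorname{Ad}\mathbb E_{\mathbf s}$, where $\mathbb E_{\mathbf s}$ is a finite product of factors $\Psi_v^{\pm1}$ with $v\in C_{\mathbf s}$. These transformations commute with mutations [GS18].

Let $\mathbf s'=\mu_e^+\mathbf s$. Then $\mathbb E_{\mathbf s}\Psi_e^{-1}$ and $\Psi_{-e}^{-1}\mathbb E_{\mathbf s'}$ both induce the transition from $\mathbf s'$ to $\mathbf s[1]$. The inverse transition takes each universally Laurent monomial $Y_v$ of $\mathbf s[1]$ to a Laurent polynomial. By the two descriptions, this polynomial is supported in $v+(C_{\mathbf s}\cap C_{\mathbf s'})$. Such $v$ span $\Lambda$. Considering a minimal exponent outside the intersection, we conclude that
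$$\mathbb E_{\mathbf s}=g\,\Psi_e,\qquad\mathbb E_{\mathbf s'}=\Psi_{-e}\,g,\qquad\operatorname{supp}g\subset C_{\mathbf s}\cap C_{\mathbf s'}.\tag{7.1}$$
This intersection meets each line $v+\mathbb Ze$ in a finite set. Since $\mu_e^-$ is inverse to $\mu^+_{-e}$, there is a similar formula for $\mu_e^-$.

For $p\in\Lambda$, factor $\mathbb E_{\mathbf s}=\mathbb E_+^p\mathbb E_0^p\mathbb E_-^p$ according to the sign of $\omega(\cdot,p)$ on exponents. Conjugation by each factor is defined over $\Bbbk$. Indeed, a given exponent belongs to only one factor, so this follows from the integrality of $\operatorname{Ad}\mathbb E_{\mathbf s}$ by induction on degree. Put $f_p=\operatorname{Ad}\mathbb E^p_-(f)$, and let $c_p(f)$ be the coefficient of $Y_p$ in $f_p$. The map $f\mapsto(c_p(f))_p$ is unitriangular for $C_{\mathbf s}$. So there is a unique series $\vartheta_m^{\mathbf s}$, supported in $m+C_{\mathbf s}$, with $c_p(\vartheta^{\mathbf s}_m)=\delta_{pm}$.

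Let $\mathcal M$ be the space of series supported in $m+C_{\mathbf s}+\mathbb Ze$ whose component on each line $v+\mathbb Ze$ lies in $\mathbb L_e$. Mutate at $e$ with sign $+$ if $\omega(e,p)<0$, and with sign $-$ otherwise. For $f\in\mathcal M$, (7.1) shows that $c_p(f)$ is unchanged. It also shows that $f_p$ is unchanged if $\omega(e,p)\neq0$.

On a single line, the $c_p$ read off the coefficients of $\operatorname{Ad}\Psi_e(f)$ if $\omega(e,\cdot)<0$ there, and those of $f$ otherwise. This is a bijection from that component of $\mathbb L_e$ onto the finitely supported functions on the line. Each component affects only finitely many $c_p$ on any higher line. So the equations $c_p(f)=\delta_{pm}$ can be solved in $\mathcal M$, line by line. By unitriangularity, the solution is $\vartheta_m^{\mathbf s}$, and its mutation is a series $\vartheta$ of the new seed. The indices correspond by a piecewise linear bijection.

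Choose $p$ with $\omega(e,p)<0$ for all mutable $e$ of $\mathbf s$. The signs it dictates are those of the sequence from $\mathbf s$ to $\mathbf s[1]$, and in $\mathbf s[1]$ we have $f_p=f$. Thus $(\vartheta_m^{\mathbf s})_p=\vartheta_{m'}^{\mathbf s[1]}$, where $m'$ is the index corresponding to $m$. This series is supported in the finite set $(m+C_{\mathbf s})\cap(m'-C_{\mathbf s})$. Every seed is of the form $\mathbf s[1]$, so all these series are Laurent polynomials. They therefore lie in $\mathbb L$ and satisfy (1). Property (2) is clear from the construction.

For $f\in\mathbb L$, compute $c_m(f)$ in both $\mathbf s$ and $\mathbf s[1]$. Its nonvanishing bounds $m$ from below and $m'$ from above. Since $m'\in m+C_{\mathbf s}$, the sum $f=\sum c_m(f)\vartheta_m$ is finite. All operators used are defined over $\Bbbk$, so the same argument applies at $q=1$. ∎

### 7.2. The quotient by $\mathcal I_c$

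**Proposition 7.2.** *In a good chart, the natural map $\mathbb L_{G,S^\circ}/\mathcal I_c\to\mathbb L_0^c$ is an isomorphism.*

*Proof.* Each component of $S^\circ$ has at least two special points, so its Donaldson–Thomas transformation is a cluster transformation [GS19]. For the once-punctured monogon, this is inherited from the once-punctured bigon, which contains it as a full subseed by the argument of Lemma 3.3; see [Mu16] and also [IIO21]. So Proposition 7.1 applies to $S^\circ$.

Let $\bar C\subset\Lambda_0$ be the image of $C$. It is strictly convex: give each $\flat$-vector weight $1$ and each $\delta_i$ a large weight. The images $\bar\vartheta_m$, $m\in\Lambda_0$, are therefore linearly independent. By (2), they are the images of a basis of $\mathbb L_{G,S^\circ}/\mathcal I_c$. This proves injectivity.

For surjectivity we first set $q=1$. Consider the lattice $\Lambda_0\oplus\mathbb Z^{\{e\}}$, and extend each functional $\omega(e,\cdot)/d_e$ by the $e$-th coordinate. Together with the vectors $e\in\Lambda_0$, these functionals define a cluster $\mathcal A$-variety. The classical version of $\mathbb L_0^c$ is the part of its upper cluster algebra supported on $\Lambda_0$.

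By [GHKK18, Proposition 0.7], the upper cluster algebra is spanned by theta functions provided that the cluster complex lies in no half-space and that, in some seed, the exchange vectors lie in a strictly convex cone. The first condition follows from the cluster Donaldson–Thomas transformation, and the second was just checked. These theta functions are specializations of theta functions with principal coefficients, so they lift to $S^\circ$. By (3), the $\bar\vartheta_m$ therefore span the classical ring.

Now let $f\in\mathbb L_0^c$. We may assume that $f$ is supported in a finite set $\Xi=(m_0+\bar C)\cap(m_1-\bar C)$. Let $J$ be the set of $m$ with $m,m^*\in\Xi$. After subtracting a $\Bbbk$-combination of the $\bar\vartheta_m$, $m\in J$, we may assume that $f$ has no exponent in $J$.

Suppose $f\ne0$. Divide it by the largest possible power of $q^{1/2}-1$ and set $q^{1/2}=1$. We get a nonzero finite combination of classical $\bar\vartheta_m$, supported in $\Xi$. By triangularity at both ends, it involves only $m\in J$. It then has an exponent in $J$, which is a contradiction. ∎

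*Proof of the Main Theorem.* The isomorphism $\eta_c$ and its equivariance are given by Lemma 3.3 and Theorem 6.2. Put
$$R_G(c)=\eta_c^{-1}\big(\Bbbk[w^\beta]^W\big).$$
This does not depend on the chart, since the maps $\varphi$ fix every $w^\beta$.

For $\nu\ne0$ there is a $W$-invariant $\pi$ with $\pi(q^{2\nu}w)\ne\pi(w)$. So the centralizer of $\Bbbk[w^\beta]^W$ in $\mathbb L_{\rm res}$ consists of the elements of degree zero. These are also the $\gamma$-invariant elements. By (5.2), the centralizer of $R_G(c)$ is thus the fixed ring of the Dehn twist.

Condition (3) of Definition 4.1 forbids poles of an element of degree zero along the $\pi_{\alpha_i,k}$. By $W$-invariance, such an element has no poles at all. The degree zero elements therefore form $(\mathbb L_0^c)^W$, which is $(\mathbb L_{G,S^\circ}/\mathcal I_c)^W$ by Proposition 7.2. In degree zero the maps $s_i$ and $\varphi$ are the usual Weyl group action and transition maps of $S^\circ$. The restriction of $\eta_c$ is therefore the equivariant isomorphism required by Conjecture 1.1. ∎

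**Remark 7.3.** Theorem 5.5 and the identity $\eta_2\mu=\varphi\eta_1$ use no assumption on $G$. They apply in particular to $PGL_2$ on the once-punctured torus, a case omitted from the gluing theorem of [SS25]. There the torus of $S^\circ$ is commutative, so $\mathbb L_{G,S^\circ}/\mathcal I_c=\Bbbk[\Lambda_0]=\mathbb L_0^\flat$. The map $s_1$ is the usual monomial action of the diagonal Weyl group. Conjecture 1.1 follows in this case too.
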